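\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,enumerate,hyperref}
\usepackage[parfill]{parskip}
\newcommand{\bz}{\mathbb Z}
\newcommand{\mcg}{\mathrm{MCG}}
\newcommand{\ca}{\mathcal A}
\newcommand{\cg}{\mathcal G}
\newcommand{\ct}{\mathcal T}
\newcommand{\cl}{\mathcal L}
\newcommand{\safe}{\mathcal R}
\newcommand{\by}{\mathbf y}
\newcommand{\bR}{\mathbf R}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sep}{Sep}
\newtheorem{theorintro}{Theorem}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Question}[Prop]{Question}
\newtheorem*{mquestion}{Motivating Question}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\numberwithin{equation}{section}

\title[Quasi-isometric rigidity in infinite genus]{Quasi-isometric rigidity for mapping class groups of infinite-genus surfaces}
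\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S_n$ be the orientable surface with exactly $n$ ends, all accumulated by genus. We prove that the mapping class groups of the surfaces $S_n$ lie in pairwise distinct quasi-isometry classes. For $n\geq5$ we prove that every quasi-isometry of the extended mapping class group is at bounded distance from a unique left multiplication.
\end{abstract}
\maketitle

\section{Introduction}

This paper asks how much of an infinite-type surface can be read from the large-scale geometry of its mapping class group. Durham, Fanoni and Vlamis \cite{DFV} showed that there is such a geometry to study: when the finite-invariance index $\mathfrak f(S)$ is at least four, $\mcg(S)$ has unbounded orbits on a connected graph of curves, so it is not coarsely bounded in Rosendal's sense \cite{Ros}. Mann and Rafi \cite{MR} then proved that many big mapping class groups have word metrics that are well defined up to quasi-isometry. The basic rigidity question of geometric group theory therefore makes sense for them.

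\begin{mquestion}
Does the quasi-isometry type of $\mcg(S)$ determine $S$? Does every quasi-isometry come from a homeomorphism?
\end{mquestion}

We treat the surfaces $S_n$ with $n$ ends, all accumulated by genus. The first three are the Loch Ness monster, Jacob's ladder and the tripod, and $\mathfrak f(S_n)=n$ for $n\geq2$.

\begin{mthm}
The quasi-isometry type of $\mcg(S_n)$ determines $n$. If $n\geq5$, the quasi-isometry group of $\mcg(S_n)$ is the extended mapping class group $\mcg^\pm(S_n)$.
\end{mthm}

\subsection{Motivation and context}
For finite-type surfaces, quasi-isometric rigidity is a theorem of Behrstock--Kleiner--Minsky--Mosher \cite{BKMM} and Hamenst\"adt \cite{Ham}. Rafi--Schleimer \cite{RS} deduced the analogous theorem for curve graphs. These results rest on flats of maximal dimension, which $\mcg(S_n)$ lacks, since its rank is infinite for $n\geq2$ \cite{GRV}.

The classification of big mapping class groups up to quasi-isometry is raised in \cite[Problem 2.46(b)]{K3}. There are now graph models for these groups \cite{SC,KS}, results on their asymptotic dimension, rank and divergence \cite{GRV,KS,BQR}, and a classification of the hyperbolic ones for stable surfaces \cite{BV}. As far as we know, none of these distinguishes two of the groups $\mcg(S_n)$ with $n\geq5$. Rigidity can also fail badly nearby: Domat--Hoganson--Lyman \cite{DHL} showed that the homeomorphism groups of all countably infinite end spaces fall into just three coarse equivalence classes.

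\subsection{Discussion of results}
Each group below carries the word metric of an open, coarsely bounded generating set.

\begin{theorintro}\label{thm:class}
If $\mcg(S_n)$ and $\mcg(S_{n'})$ are quasi-isometric, then $n=n'$.
\end{theorintro}

\begin{theorintro}\label{thm:rigid}
Let $n\geq5$ and let $q$ be a quasi-isometry of $\mcg^\pm(S_n)$. There is a unique $f\in\mcg^\pm(S_n)$ such that $\sup_g d(q(g),fg)$ is finite. This supremum is bounded in terms of $n$, the generating set and the constants of $q$.
\end{theorintro}

\begin{Cor}\label{cor:groups}
Let $n\geq5$. If a group $H$ with a word metric is quasi-isometric to $\mcg(S_n)$, then some homomorphism $H\to\mcg^\pm(S_n)$ is a quasi-isometry.
\end{Cor}

The proofs use local infiniteness in place of top-dimensional flats. A sphere with $n$ holes that separates the ends of $S_n$ determines a coarsely locally finite subset of the group. This subset is linked by $(n-1)$-spheres of bounded size whose fillings must either pass near it or be arbitrarily large. We show that no coarsely locally finite set is linked in this way in a lower dimension. We then analyze dimension $n-1$ well enough to see that quasi-isometries permute the $n$-holed spheres.

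\subsection{Outline}
After fixing conventions in \S\ref{sec:conv}, we model the group by colored graphs in \S\ref{sec:graphs}. A graph that is tethered to an end can be moved arbitrarily far by recoloring handles near that end. In \S\ref{sec:helly} we prove a Helly property for disjoint subsurfaces, and in \S\ref{sec:tethers} we compute the homology of a complex that records the possible tethers. Theorem \ref{thm:class} is proved in \S\ref{sec:class}, and Theorem \ref{thm:rigid} in \S\ref{sec:cores} and \S\ref{sec:rigid}. The cases left open are in \S\ref{sec:low}.

Several ideas come from elsewhere. The linking spheres are modeled on Webb's short loops with large filling area in arc complexes \cite{Webb}. Recognizing subsets by local homology is the strategy of \cite{BKMM}. The word \emph{tether} is from \cite{HV}, and cutting an arc at its first crossing is the surgery used in \cite{HPW}. Homology is used to bound word length from below in \cite{GRV}. In \S\ref{sec:helly} we use boundary compressions in a product in the manner of \cite{FH}.

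\section{Conventions and standard definitions}\label{sec:conv}

The group $\mcg(S_1)$ is coarsely bounded \cite{MR}, so let $S=S_n$ with $n\geq2$. Call its ends $e_1,\dots,e_n$ and put $G=\mcg^\pm(S)$. For a subsurface $Y$, elements of $\mcg(Y)$ fix $\partial Y$ pointwise and are extended by the identity.

\emph{Bounded} means bounded in terms of $n$, the constants of the quasi-isometry under discussion, and bounds already specified. Bounds never depend on the genus of a subsurface. Two graphs \emph{meet boundedly} if their union has boundedly many edges.

\subsection{Cores and spines}
A \emph{core} is a compact planar subsurface $K$ with $n$ boundary curves, the $i$th of which cuts off a neighborhood $U_i(K)$ of the single end $e_i$. A \emph{spine} is an embedded graph, made of two vertices joined by $n$ edges, whose regular neighborhood is a core. Let $X$ be the set of isotopy classes of spines.

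The group $G$ acts transitively on $X$, and a stabilizer contains $\prod\mcg(U_i)$ with finite index. Each factor is conjugate into every neighborhood of the identity, so the stabilizer is open and coarsely bounded. By \cite{MR} it generates $G$ together with finitely many other elements. This makes $X$ the vertex set of a connected graph with finitely many orbits of edges, and the orbit map $G\to X$ is a quasi-isometry (see \cite{BDHL}). We work in $X$, with metric $d$.

Let $X_Y$ be the set of spines that can be isotoped off $Y$. Suppose $Y$ is an essential annulus, or a compact subsurface that supports a pseudo-Anosov map. Projecting the simple closed curves in a spine to the curve graph of $Y$ gives a coarse map on $X\sm X_Y$, and adjacent spines have boundedly close projections. Dehn twists and pseudo-Anosov maps, respectively, act with positive translation length \cite{MM1,MM2}.

As in \cite{DFV}, let $\sep_2$ denote the set of separating curves with at least two ends on each side. These curves cross every spine, and they include all essential curves of a core $K$. Let $M(K)\subset X$ be the set of spines of $K$. By the distance formula of \cite{MM2}, $M(K)$ is \emph{locally finite}, meaning that it meets each ball in a finite set. It is therefore coarsely equivalent to the extended mapping class group of the $n$-punctured sphere.

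\begin{Lem}[Change of coordinates]\label{lem:coc}
Given two graphs with boundedly many edges in a compact connected surface, some homeomorphism fixing the boundary pointwise moves the first so that it meets the second boundedly.
\end{Lem}
\begin{proof}
Sort the boundary components that meet neither graph by the pair of complementary regions containing them. Distribute all but a bounded amount of the genus among such pairs, compatibly with the genera of the regions. In the complement of either graph, the share of each pair can be cut off by a single curve. A homeomorphism matches the two resulting systems of subsurfaces. What remains has bounded complexity, and there it suffices to consider finitely many graphs.
\end{proof}

\subsection{Ultrapowers}
Fix a nonprincipal ultrafilter on $\mathbb N$. A \emph{nonstandard} object is a sequence of ordinary objects, and a statement about it is required to hold for almost every term. Constant sequences are called \emph{standard}. A nonstandard number is \emph{finite} if it is almost everywhere at most some constant. Thus a nonstandard compact surface may have infinite genus, and two nonstandard curves may or may not \emph{meet finitely}. Let $X^*$ be the set of nonstandard spines at finite distance from $X$. We use the following principle.

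\begin{itemize}
\item[(U)] If every nonstandard instance of a problem, with data of size at most $m$, has a solution of finite size, then every such instance has a solution of size bounded in terms of $m$.
\end{itemize}

Otherwise, for each $k$ some standard instance has no solution of size at most $k$, and these instances form a nonstandard one with no finite solution.

\section{Colored graphs}\label{sec:graphs}

\subsection{A model for the group}

\begin{Def}
A \emph{colored graph} is a finite connected graph $\Theta\subset S$, up to isotopy, with a color in $\{1,\dots,n\}$ for each complementary region, such that the region containing $e_i$ has color $i$. Its \emph{size} is its number of edges. A \emph{move of size $m$}, between graphs of size at most $m$, either passes between $\Theta\subset\Theta'$ with agreeing colors or recolors a relatively compact region of genus at most $m$. Two graphs are \emph{$m$-close} if at most $m$ such moves connect them.
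\end{Def}

Let $L_i(\Theta)\subset H_1(S;\mathbb Q)$ be spanned by the homology of the regions of color $i$, and set
\[
h(\Theta,\Theta')=\sum_i\dim\frac{L_i(\Theta)+L_i(\Theta')}{L_i(\Theta)\cap L_i(\Theta')}.
\]

\begin{Lem}\label{lem:h}
\begin{enumerate}[(a)]
\item The pseudometric $h$ is bounded on pairs of $m$-close graphs.
\item If a subsurface of genus $g$ has one color for $\Theta$ and another for $\Theta'$, then $h(\Theta,\Theta')\geq2g$.
\item Two graphs that meet boundedly are boundedly close if the regions of their union on which the colors differ have bounded genus. This holds when $h$ is bounded.
\end{enumerate}
\end{Lem}
\begin{proof}
Adding an edge changes each $L_i$ by at most one dimension, and a region recolored by a move has bounded first Betti number. This gives (a). In (b), if the first color is $i$, the subsurface gives a symplectic subspace of $L_i(\Theta)$ of dimension $2g$ that is orthogonal to $L_i(\Theta')$. For (c), pass to the union, adding an arc if it is disconnected, and recolor.
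\end{proof}

\begin{Prop}\label{prop:model}
Each colored graph $\Theta$ has a spine $[\Theta]$ in its regular neighborhood such that the following holds for graphs of bounded size: $\Theta$ is boundedly close to $[\Theta]$, and $\Theta,\Theta'$ are boundedly close if and only if $d([\Theta],[\Theta'])$ is bounded.
\end{Prop}
\begin{proof}
In a regular neighborhood of $\Theta$, choose $n$ disjoint curves that bound a planar subsurface, with the $i$th enclosing the boundary components of color $i$. They bound a core. Let $[\Theta]$ be a spine of it, chosen once for each combinatorial type. By Lemma \ref{lem:h}(c), $\Theta$ is boundedly close to $[\Theta]$, and adjacent spines are boundedly close.

For the converse it suffices to treat one move. So suppose that spines $x,x'$ meet boundedly, lie in a connected subsurface $N$ of bounded complexity, and have the same colors outside $N$. Let $K$ be the core of $x$. After adding to $N$ a handle from each noncompact complementary region, each $N_i=N\cap U_i(K)$ has positive genus. Choose $K\subset K^+\subset N$ with $n$ boundary curves and the same genus as $N$.

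The groups $\mcg(K^+)$ and $\mcg(N_i)$ generate $\mcg(N)$. To see this, cap all but one boundary component of each color and restore them one at a time. By the Birman exact sequence \cite{FM}, we need only generate the pushes of a restored component, say of color $i$. We have the pushes within $N_i$, including one along a nonseparating simple loop of $K^+$. Its conjugates under $\mcg(K^+)$ generate the pushes within $K^+$. These include a push along a nonseparating loop of each $N_j$, whose conjugates under $\mcg(N_j)$ generate the pushes within $N_j$.

By the classification of surfaces, $x'=fx''$ for some spine $x''\subset K^+$ and some $f\in\mcg(N)$. There are boundedly many abstract configurations $(N,x,x')$. For each, fix $x''$ and a word for $f$ in the subgroups above. Letters in $\mcg(N_i)$ fix $x$. Any two embeddings of $K^+$ whose boundary curves cut off the ends differ by an element of $G$. Hence the other letters move $x$ boundedly and $d(x,x'')$ is bounded. So is $d(x,x')$.
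\end{proof}

We measure distances between colored graphs using the spines $[\Theta]$.

\subsection{Tethers and walls}
Let $\Sigma\subset S$ be compact, with boundary curves $\delta_1,\dots,\delta_n$ cutting off the ends, and fix points $p_i\in\delta_i$. For $I\subset\{1,\dots,n\}$, a graph \emph{of type $I$} is a colored graph in $\Sigma$ that contains $\delta_i$ for $i\in I$ and misses the other $\delta_j$. For such graphs, isotopies fix $\partial\Sigma$ pointwise and moves stay in type $I$. Lemma \ref{lem:h} still holds. We \emph{forget} an index $i$ by pushing the graph off $\delta_i$ into the interior.

Beyond $\delta_i$, choose loops $b_i^R$ for $R\geq1$, based at $p_i$ and otherwise disjoint, that bound nested compact subsurfaces of genus $R$. Let $\Theta$ have type $I$ and let $\bR\in\bz_{\geq0}^I$. The \emph{push} $\Theta(\bR)$ is obtained, for each $R_i>0$, by adding $b_i^{R_i}$ and giving its inside the color $i+1\pmod n$. Write $|\bR|=\max R_i$. For graphs of bounded size we have:
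\begin{itemize}
\item[(P1)] If $\Theta,\Theta'$ are boundedly close in type $I$ and $\bR,\bR'$ differ by at most one in each coordinate, then $d(\Theta(\bR),\Theta'(\bR'))$ is bounded. Forgetting an index with $R_i=0$ does not change the push.
\item[(P2)] There is a bounded $D$ such that $d(\Theta(\bR),x)\geq|\bR|/D-D$ for every spine $x\subset\Sigma$.
\end{itemize}
These follow from Proposition \ref{prop:model} and Lemma \ref{lem:h}. The bound in (P1) does not depend on $\bR$.

A \emph{wall of type $k$} is a compact connected $\pi_1$-injective subsurface $Z\subset\Sigma$ that contains $\delta_k$, misses the other $\delta_j$, and has connected complement. Its \emph{frontier} is $\partial Z\sm\delta_k$. A graph of size at most $m$ is \emph{$m$-clean} for a system of disjoint walls if, after an isotopy, it meets their frontiers at most $m$ times and every region meeting a wall of type $k$ has color $k$.

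\begin{Lem}\label{lem:retreat}
Let $\Theta$ have type $I$ and be $m$-clean for disjoint walls, and let $Z$ be the one of type $k$. If $k\notin I$, then $\Theta$ is boundedly close to a graph that misses $Z$. If $k\in I$ and $a\subset\Theta$ is an arc of $Z$ from $\delta_k$ to the frontier, then $\Theta$ is boundedly close to a graph that meets $Z$ in $\delta_k\cup a$. In both cases the new graph is boundedly clean for all the walls.
\end{Lem}
\begin{proof}
Add copies, just outside $Z$, of the frontier curves that $\Theta$ meets. Connect the components of the part outside $Z$ by arcs in $\Sigma\sm Z$ that meet $\Theta$ and the other frontiers boundedly. This is possible because each wall is connected, so no arc needs to visit it twice. Then delete the unwanted edges inside $Z$.
\end{proof}

In particular, once $k$ is forgotten, all of $\mcg(Z)$ moves $\Theta$ boundedly.

\subsection{Galaxies and states}
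Now let $\Sigma$ be nonstandard, and consider only graphs of finite size. A \emph{galaxy} of type $I$ is a class of graphs of type $I$ under the relation of being finitely close. \emph{Clean} means $m$-clean for some finite $m$. A wall is \emph{clean in} a galaxy if some member of the galaxy is clean for it.

Give $\Sigma$ a hyperbolic metric with geodesic boundary. A \emph{$k$-loop} is a simple geodesic loop at $p_k$ that separates two of the other $\delta_j$. A \emph{state} of type $I$ is a graph made of a primitive closed geodesic $y$ that fills a core and, for each $i\in I$, the curve $\delta_i$ and a simple geodesic arc from $p_i$ to $y$ whose interior misses $y$. Every $k$-loop crosses $y$, and for $n\geq3$ any two such geodesics $y$ intersect. For $n=2$ we use only galaxies and states of type $\emptyset$.

\begin{Lem}\label{lem:states}
\begin{enumerate}[(a)]
\item Let $a$ be the arc from $p_k$ to $y$ in a state. A $k$-loop homotopic to $awa^{-1}$, where $w$ is a finite edge path in $y$, meets $y\cup a$ finitely.
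\item Let $\mu$ be a system of closed geodesics and geodesic loops at the $p_i$ whose total intersection number with $\Theta$ is finite. Then the galaxy of $\Theta$ contains a state that meets $\mu$ finitely.
\item Any two states in a galaxy are joined by a finite sequence of states in it whose consecutive terms meet finitely.
\end{enumerate}
\end{Lem}
\begin{proof}
(a) A lift of the loop crosses exactly those lifts of $y$ that separate its endpoints. These all meet the lift of $w$, so they form a finite set. The regions visited are determined by the order of crossing, which leaves finitely many combinatorial possibilities. Hence the loop has finitely many segments in the region containing $a$, and each is homotopic, rel endpoints, to a finite edge path in $a$ and the boundary of that region. The region is locally convex, so geodesic arcs in it with endpoints on its boundary cross minimally.

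(b) In a regular neighborhood of $\Theta$, choose a curve that fills the core of $[\Theta]$ and, for each $i\in I$, a simple loop at $p_i$ that separates two other boundary curves. Choose them of finite combinatorial length, and straighten them. Geodesics are in minimal position, and a finite system of curves and arcs has only finitely many minimal positions up to isotopy. So their union meets $\mu$ finitely and can be isotoped to meet $\Theta$ finitely. Cutting each loop at its first crossing with the closed geodesic gives a state, which is in the galaxy by Lemma \ref{lem:h}(c).

(c) Apply this construction along a finite sequence of moves, and use (a) at the two ends.
\end{proof}

\section{Avoiding disjoint walls}\label{sec:helly}

\begin{Prop}\label{prop:helly}
If disjoint walls are each clean in a galaxy $\cg$, then a single graph in $\cg$ is clean for all of them.
\end{Prop}
\begin{proof}
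Let $\cg$ have type $I$. By induction, let $\Theta\in\cg$ be clean for the union $Y$ of all but one of the walls, and let $\Theta'\in\cg$ be clean for the last wall $Y'$. Realize frontiers and multicurves by geodesics, separating parallel copies slightly.

A \emph{colored multicurve} $z$ consists of finitely many disjoint curves, none bounding a disk, with colors on its regions such that $\delta_i$ has color $i$ and adjacent colors differ by one. Call $z$ \emph{admissible} if it misses $Y$ and is contained, with agreeing colors, in a graph of $\cg$ that is clean for $Y$.

\emph{Step 1: reconnecting a multicurve.}
A \emph{completion} of $z$ is a graph made of $z$, the $\delta_i$ with $i\in I$, and finitely many arcs, which is colored like $z$ and is clean for $Y$. Let $W$ be a geodesic graph of finite size containing a state of $\cg$. A completion is \emph{adapted to $W$} if its added arcs meet $W$ finitely outside $Y$. Such completions exist. Indeed, any two points are joined by a path crossing $W$ finitely, the part between its first and last visits to a wall can be replaced by an arc in that wall, and we keep only the subarcs needed for connectivity.

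We claim that, for admissible $z$, every adapted completion lies in $\mcg(Y)\cdot\cg$. Take two completions adapted to $W$. Cut $\Sigma$ along $z$, the frontier of $Y$, and $W\sm Y$, and apply Lemma \ref{lem:coc} in each piece. This gives $g_1\in\mcg(Y)$, and $g_2$ supported outside $Y$ and fixing $z\cup W$, such that $g_1g_2$ takes one completion into the galaxy of the other. The map $g_2$ preserves $\cg$, since it fixes a state, and it commutes with $\mcg(Y)$. So either all or none of the completions adapted to $W$ lie in $\mcg(Y)\cdot\cg$.

If $W$ and $W'$ meet finitely, a completion adapted to $W\cup W'$ is adapted to both. By Lemma \ref{lem:states}(c), the alternative is therefore independent of $W$. Finally, Lemma \ref{lem:states}(b) gives a state $W$ that meets $z$ and the frontier of $Y$ finitely. Some completion then meets all of $W$ finitely, and it lies in $\cg$ by Lemma \ref{lem:h}(c). This proves the claim. Thus any adapted completion can be changed inside $Y$ so that it lies in $\cg$.

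\emph{Step 2: moving the multicurve off $Y'$.}
Interpolate between the colors in a neighborhood of $\Theta$ to get a function $\Sigma\to[1,n]$ that equals $i$ near $\delta_i$ and is locally constant on $Y$. After discarding curves that bound disks, its half-integer level curves form an admissible $z$. Likewise $\Theta'$ gives a colored multicurve $z'$ missing $Y'$. A finite sequence of moves gives a homotopy between the two functions, each stage of which is an isotopy or takes place in a subsurface of finite complexity. Its half-integer level sets form a cooriented surface $F\subset\Sigma\times[0,1]$ of finite complexity, with $\partial F=z\times0\cup z'\times1$. Discard closed components, and let $c(F)$ be the sum of $\max(2b_1-1,0)$ over the components. Compressing or capping off a boundary curve does not increase $c(F)$, and cutting along an essential arc decreases it.

Suppose $z$ cannot be isotoped off $Y'$. Since $\Theta'\cap Y'$ has finite size, $Y'$ is filled by simple curves and simple loops at its boundary base point that each meet $\Theta'$ finitely. So $z$ crosses the geodesic representative $\gamma$ of one of them; here we allow frontier curves. Compress $F$ until no circle of $F\cap(\gamma\times[0,1])$ bounds a disk in $\gamma\times[0,1]$. Since $z'$ misses $\gamma$, every arc of this intersection has both ends at level $0$. An outermost arc cuts off a disk whose base is an arc $\beta\subset\gamma$. That arc is essential in $F$, since otherwise $\beta$ would be homotopic into $z$, contrary to minimal position. Boundary compression along the disk lowers $c(F)$ and replaces $z$ by the colored multicurve $z_1$ obtained by surgery along $\beta$.

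By Lemma \ref{lem:states}(b), some state $W$ of $\cg$ meets $\gamma$ finitely. By Step 1, $\cg$ contains a completion of $z$ adapted to $W\cup\gamma$. This completion meets $\beta$ finitely, and $\beta$ misses $Y$. Adding the band along $\beta$ shows that $z_1$ is admissible.

After finitely many steps we reach an admissible multicurve that misses $Y'$. Choose a state that meets the frontier of $Y'$ finitely, and an adapted completion that does too. Step 1 turns this completion into the required graph.
\end{proof}

\begin{Cor}\label{cor:helly}
Let $K$ be a core. A spine that is boundedly near each $X_{U_i(K)}$ is boundedly near $M(K)$.
\end{Cor}
\begin{proof}
Take a nonstandard such spine, and let $\Sigma$ contain $K$ and the moves involved. Its galaxy contains a graph that is clean for all the walls $U_i(K)\cap\Sigma$. By Lemmas \ref{lem:coc} and \ref{lem:h}(c), that graph is finitely close to a spine of $K$. Now apply (U).
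\end{proof}

\section{The tether complex}\label{sec:tethers}
In this section $n\geq3$ and $\Sigma$ is nonstandard.

\subsection{One end}
Fix a galaxy $\cg$ of type $I$ and an index $k\notin I$. Let $\ct$ be the set of galaxies of type $I\cup\{k\}$ that forget to $\cg$. We denote a state of $\cg$ and its closed geodesic by the same letter $y$. Adding $\delta_k$ and an arc $a$ from $\delta_k$ to $y$, with interior missing $y$, gives a galaxy $\langle y,a\rangle\in\ct$. Let $\ca(y)$ be the set of these galaxies. Equivalently, $t\in\ca(y)$ when some graph in $t$ meets the state $y$ finitely. This description shows that $\ca$ is natural under homeomorphisms, after straightening.

A \emph{loop of $t\in\ct$} is a $k$-loop homotopic to a finite edge path in some graph of $t$. Following a sequence of moves, we can join any two loops of $t$ by a finite sequence of loops of $t$ whose consecutive terms meet finitely. Their initial segments, up to the first crossing with $y$, therefore define a single element $\pi_y(t)\in\ca(y)$. It depends only on the galaxy of type $\{k\}$ to which $t$ forgets. We have
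\begin{equation}\label{eq:proj}
\pi_y(t)=\langle y,a\rangle\ \text{ if $a$ meets a loop of $t$ finitely},\qquad \pi_y(t)=t\ \text{ if } t\in\ca(y).
\end{equation}
The first statement is immediate. The second follows from it and Lemma \ref{lem:states}(a), after straightening the arc.

For a finite family $\by$ of states, let $\ca(\by)=\bigcap_{y\in\by}\ca(y)$. Let $Z(\by)$ be the region containing $\delta_k$ in the complement of their closed geodesics. The union of these geodesics is connected, so $Z(\by)$ is a wall once it is shrunk slightly.

\begin{Lem}\label{lem:wall}
Suppose $\ca(\by)\neq\emptyset$, and let $Z=Z(\by)$. Then $Z$ is clean in every $t\in\ca(\by)$, and $\mcg(Z)$ acts transitively on $\ca(\by)$. Moreover $\langle y,a\rangle\in\ca(\by)$ for every arc $a$ in $Z$ from $\delta_k$ to some $y\in\by$.
\end{Lem}
\begin{proof}
Let $t\in\ca(\by)$ and $y\in\by$. Follow a loop of $t$ until it first meets a member $y_1$ of $\by$. This gives an arc $a_1$ in $Z$, and $t=\langle y_1,a_1\rangle$ by \eqref{eq:proj}. Continue along a simple path in $y_1$ until it first meets $y$, and call the result $a_2$. By Lemma \ref{lem:states}(a), some loop of $t$ meets $y_1\cup a_1$ finitely. So $t=\langle y,a_2\rangle$. The arc $a_2$ leaves $Z$ only once, which proves that $Z$ is clean in $t$.

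Now let $a$ be an arc in $Z$ ending on $y$. Choose $g\in\mcg(Z)$ such that $ga_1$ meets $a$ finitely. Then $\langle y,a\rangle=\langle y,ga_2\rangle=gt$. This lies in $\ca(\by)$, because $g$ fixes every state in $\by$. By the first paragraph every element of $\ca(\by)$ has the form $\langle y,a\rangle$ for such $y$ and $a$, so the action is transitive.
\end{proof}

Call a finite family \emph{connected} if the sets $\ca(y)$ have connected nerve. States that meet finitely have intersecting sets $\ca$, so by Lemma \ref{lem:states}(c) every finite family lies in a connected one.

\begin{Lem}\label{lem:tree}
For a connected family $\by$, there is a tree with vertex set $\bigcup_{y\in\by}\ca(y)$ in which each $\ca(y)$ spans a subtree. Furthermore, an element of $\ct$ is determined by the galaxy of type $\{k\}$ to which it forgets.
\end{Lem}
\begin{proof}
Fix a $k$-loop $r$. Order $\by$ by the time at which $r$ first meets each geodesic, breaking ties arbitrarily. Let $s(y)\in\ca(y)$ be given by the initial segment of $r$ up to $y$. For $y\leq y'$ we have:
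\begin{enumerate}[(i)]
\item if $\ca(y)\cap\ca(y')\neq\emptyset$, then $s(y)\in\ca(y')$;
\item if $s(y')\in\ca(y)$, then $s(y')=s(y)$.
\end{enumerate}
Statement (i) is Lemma \ref{lem:wall} for the pair $y,y'$. For (ii), some loop of $s(y')$ meets the longer initial segment finitely, by Lemma \ref{lem:states}(a). It then meets the shorter one finitely, and \eqref{eq:proj} applies.

For a vertex $t$, let $m(t)$ be the first $y$ with $t\in\ca(y)\sm\{s(y)\}$, if there is one, and call $s(m(t))$ the parent of $t$. By (ii), $m$ strictly increases on passing to the parent, as long as it is defined. Joining vertices to their parents therefore gives a forest, with one parentless vertex in each component. By (i), the parent of any $t\in\ca(y)\sm\{s(y)\}$ lies in $\ca(y)$. So each $\ca(y)$ spans a subtree, and the forest is connected.

For the last statement, take $t\neq t'$ in such a union and let $r$ be a loop of $t'$. Then $t'$ has no parent, by \eqref{eq:proj}, so $t$ has one. For $y=m(t)$ we get $\pi_y(t)=t\neq s(y)=\pi_y(t')$.
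\end{proof}

\subsection{All ends}
Fix a galaxy of type $\emptyset$. By Lemma \ref{lem:tree} and induction, a galaxy of type $I$ above it is determined by its $|I|$ galaxies of singleton type. So the galaxies of nonempty type above it form a simplicial complex $\Lambda$ of dimension $n-1$, with vertex set $\ct_1\sqcup\dots\sqcup\ct_n$. We call it the \emph{tether complex}, and we write joins as products. From now on $\ca_k(\by)\subset\ct_k$ and $Z_k(\by)$ refer to states of type $\emptyset$.

Suppose a wall $Z$ of type $k$ is clean in a simplex $\sigma$. By Lemma \ref{lem:retreat}, $\mcg(Z)$ acts on $\Lambda$ and fixes the vertices of $\sigma$ of other types. Call $Z$ \emph{attached} to $\sigma$ if, in addition, $Z=Z_k(\by)$ for some $\by$ such that $\ca_k(\by)$ contains a vertex of $\sigma$. Given $\sigma$ of type $I$, disjoint walls $Z_i$ attached to it, and $g_i\in\mcg(Z_i)$, the reduced cycle $\prod_{i\in I}(1-g_i)\sigma$ is an \emph{octahedron}.

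\begin{Prop}\label{prop:homology}
We have $\tilde H_j(\Lambda)=0$ for $j<n-1$, and $H_{n-1}(\Lambda)$ is generated by octahedra.
\end{Prop}
\begin{proof}
Let $\rho$ be a possibly empty simplex of type $J$. Let $Y$ be a system of disjoint walls, with types in $J$, each clean in $\rho$. For $I$ disjoint from $J$, let $\Lambda_I(\rho,Y)$ consist of the $\sigma$ with types in $I$ such that $\rho\sigma$ is a simplex in which each wall of $Y$ is clean. We show by induction on $|I|$ that its reduced homology is concentrated in degree $|I|-1$, and is generated by octahedra whose walls miss $Y$ and are attached to $\rho\sigma$. For $I=\emptyset$ this is trivial.

Let $k\in I$ and $I'=I\sm\{k\}$. The complex is obtained from $\Lambda_{I'}(\rho,Y)$ by coning off the links $\Lambda_{I'}(\rho t,Y)$ of its vertices $t$ of type $k$. By induction, it suffices to show that
\[
\bigoplus_t\tilde H_{|I'|-1}(\Lambda_{I'}(\rho t,Y))\longrightarrow\tilde H_{|I'|-1}(\Lambda_{I'}(\rho,Y))
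\]
is onto and that its kernel consists of sums of octahedra. These groups are groups of top-dimensional cycles.

Take an octahedron in the target, built on $\sigma$. By Proposition \ref{prop:helly}, one graph in $\rho\sigma$ is clean for its walls and for $Y$. Joining this graph to $\delta_k$ through the region of color $k$ gives a vertex $t$ whose link contains the octahedron. So the map is onto.

Now let $(c_t)$ lie in the kernel. For each simplex $\sigma$ that occurs, choose a connected family $\by_\sigma$ of states of $\rho\sigma$ whose sets $\ca_k$ contain every $t$ with $c_t(\sigma)\neq0$. For a state $y$ in one of these families, let $\partial y$ be the boundary curve of its core that faces $\delta_k$.

Choose $f\in\mcg(Y)$ with the following property. If three of these curves $\partial y,\partial y',\partial y''$ cross a wall of $Y$, then every curve that cannot be isotoped off that wall, other than its $\delta_j$, crosses one of $\partial y$, $f\partial y'$, $f^2\partial y''$. On a wall that supports a pseudo-Anosov map, a high power of one works. On a pair of pants with frontier $\alpha\cup\alpha'$, use a high power of both twists. Indeed, suppose a curve crosses $\alpha$ and misses all three. Then at most one of the three crosses $\alpha$, so two of them cross only $\alpha'$. The curve therefore misses $\alpha'$, and its arcs from $\alpha$ to $\alpha$ cross their arcs from $\alpha'$ to $\alpha'$, a contradiction.

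Take the tree of Lemma \ref{lem:tree} for a connected family containing all the $\by_\sigma$, $f\by_\sigma$ and $f^2\by_\sigma$. For an edge $e$, let $Z_e$ be the wall of the subfamily of states whose sets $\ca_k$ contain $e$. By Lemma \ref{lem:wall}, the ends of $e$ are $t_e$ and $g_et_e$ with $g_e\in\mcg(Z_e)$. Since $\sum c_t=0$, we can write
\[
\sum_t t\,c_t=\sum_e(t_e-g_et_e)\,c_e,
\]
where the cycle $c_e$ is the sum of the $c_t$ on one side of $e$.

If $c_e(\sigma)\neq0$, then $e$ lies on the path between two vertices $t,t'$ whose cycles involve $\sigma$. Both vertices are fixed by $f$. So each edge $e'$ of that path lies in $\ca_k(y)\cap\ca_k(fy')\cap\ca_k(f^2y'')$ for some $y,y',y''\in\by_\sigma$. It follows that $Z_{e'}$ misses each wall of $Y$, up to isotopy: either one of the three curves separates them, or the choice of $f$ applies to the frontier of $Z_{e'}$. The proof of Lemma \ref{lem:wall} represents either end $t''$ of $e'$ by an arc to $y$ that leaves $Z_{e'}$ once. As $y$ is a state of $\rho\sigma$, the wall $Z_{e'}$ is clean in $\rho t''\sigma$. Finally, $g_{e'}$ fixes $\rho\sigma$ and $Y$, so the walls of $Y$ remain clean in $\rho t''\sigma$ as $t''$ moves along the path.

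Thus $c_e$ is a cycle of $\Lambda_{I'}(\rho t_e,Y\cup Z_e)$. By induction it is a sum of octahedra, and hence so is $(t_e-g_et_e)c_e$.
\end{proof}

An \emph{$m$-corner} is a graph $\Theta$ of type $\{1,\dots,n\}$, together with disjoint walls $Z_i(\by_i)$ attached to its galaxy, for which $\Theta$ is $m$-clean. By Lemma \ref{lem:wall}, its octahedra generate the subgroup
\begin{equation}\label{eq:corner}
\bigotimes_i\tilde H_0(\ca_i(\by_i))\ \subset\ H_{n-1}(\Lambda)\ \subset\ \bigotimes_i\tilde H_0(\ct_i),
\end{equation}
which we call the \emph{group of the corner}. By Propositions \ref{prop:helly} and \ref{prop:homology}, these groups generate $H_{n-1}(\Lambda)$.

\begin{Lem}\label{lem:shrink}
Let $\Theta$ be an $m$-corner with walls $Z_i'$ and vertices $t_i$. Let $Z_i\subset Z_i'$ be a wall that is clean in $t_i$. Then the galaxy of $\Theta$ contains a graph that is boundedly clean for $Z_1,\dots,Z_n$ and at bounded distance from $\Theta$. The bounds depend only on $m$.
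\end{Lem}
\begin{proof}
Shrink one wall at a time, and drop the index. By Lemma \ref{lem:retreat}, we may assume that $\Theta\cap Z'=\delta\cup a$. Let $\Gamma$ be the stabilizer of $t$ in $\mcg(Z')$. Call an arc of $Z'$ from $\delta$ to the frontier \emph{good} if it meets $ga$ finitely for some $g\in\Gamma$. If $b$ is good, Lemma \ref{lem:retreat} applied to $g\Theta\cup b$ shows that $\Gamma$ contains every $g'\in\mcg(Z')$ for which $g'b$ meets $b$ finitely. In particular $\Gamma$ contains the maps that fix $b$. By Lemma \ref{lem:coc}, every arc that meets a good arc finitely is then good.

Take a finite sequence of loops of $t$, with consecutive terms meeting finitely, from one carried by $\Theta$ to one carried by a graph that is clean for $Z$. Cut them where they first leave $Z'$. After applying to all of them one twist power about a frontier curve of $Z'$, the first arc is good. So all are good, and the last meets the frontier of $Z$ finitely. Hence there is a good arc $b$, with the same endpoints as $a$, that crosses the frontier of $Z$ once.

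Write $b=g'ga$, where $g\in\Gamma$, the arc $ga$ meets $b$ finitely, and $g'\in\mcg(Z')$. Then $g'\in\Gamma$. So $g'g$ fixes every vertex of the galaxy of $\Theta$, and $g'g\Theta$ is the required graph.
\end{proof}

\section{Proof of Theorem \ref{thm:class}}\label{sec:class}

For $A\subset X$ and an increasing function $\psi$, let $\safe(A)$ be the simplicial complex of finite sets $s\subset X^*$ with $d(s,A)>\psi(\diam s)$. A function from a compact polyhedron to $X^*$ is \emph{safe} if each point has a neighborhood whose image is a simplex of $\safe(A)$. By fine subdivision, a safe function induces a map on homology, and this map is invariant under safe homotopies. We triangulate cubes by subdividing the unit lattice cubes without new vertices.

\subsection{Linking spheres}

\begin{Prop}\label{prop:link}
Let $q\colon X\to X'$ be a quasi-isometry, where $X,X'$ belong to $S_n,S_{n'}$ with $n,n'\geq2$. Let $K\subset S_n$ be a core and $A=q(M(K))$. For some $\psi$ depending only on the constants, there are a homomorphism $u\colon H_{n-1}(\safe(A))\to\bz$ and maps $c_x\colon\bz^n\to (X')^*$, for $x\in M(K)$, such that:
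\begin{enumerate}
\item $c_x$ has bounded Lipschitz constant, $d(c_x(0),q(x))$ is bounded, and $d(c_x(v),A)\geq|v|/D-D$ with $D$ bounded;
\item any two of the maps $c_x$ are at finite uniform distance;
\item $u(c_x(\partial[-R,R]^n))=1$ for all large standard $R$.
\end{enumerate}
\end{Prop}
\begin{proof}
Composing with $q$ and a quasi-inverse, and enlarging $\psi$, reduces us to the case where $q$ is the identity. Write $U_i=U_i(K)$. Let $Y_i\subset U_i$ be a nonstandard compact subsurface with two boundary curves that contains every standard compact subset of $U_i$. A spine of $X^*$ that misses $Y_i$ also misses $U_i$, since otherwise it would be at infinite distance by Lemma \ref{lem:h}(b). Give each other spine the $i$th sign $+$ if its projection to $Y_i$ is finitely far from a standard curve, and the sign $-$ otherwise.

For a finite set $s$, let $I(s)=\{i:d(s,X_{U_i})>\diam s\}$. For $i\in I(s)$, geodesics between points of $s$ avoid $X_{U_i}$, so the $i$th sign is constant on $s$. By Corollary \ref{cor:helly} and local finiteness of $M(K)$, we can choose $\psi$ so that $I(s)\neq\emptyset$ for every simplex $s$ of $\safe(A)$. The signs then assign to $s$ a face of the boundary of the $n$-dimensional cross-polytope. This assignment reverses inclusions, so it defines a map $\safe(A)\to S^{n-1}$. Let $u$ be the induced map on homology.

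Let $\Theta_x$ consist of $x$, $\partial K$, and one arc from $x$ to each boundary curve. Form its standard pushes, taking $\Sigma=K$. Choose $f_i\in\mcg(Y_i)$ that moves the standard curves infinitely far in the curve graph of $Y_i$, and set
\[
c_x(v)=\Big(\prod_{v_i<0}f_i\Big)\big[\Theta_x(|v_1|,\dots,|v_n|)\big].
\]
When $v_i=0$ this spine misses $U_i$ and is fixed by $f_i$. Also $f_i$ fixes $M(K)$ pointwise. So (1) follows from (P1) and (P2). Any two graphs $\Theta_x$ are finitely close in $K$, so (P1) gives (2). Finally, whenever the $i$th sign of $c_x(v)$ is defined, $v_i$ is nonzero and has that sign. The map from the boundary of a large cube to $S^{n-1}$ is therefore homotopic to radial projection, which gives (3).
\end{proof}

\subsection{Filling}
Now let $n\geq3$, $A\subset X$, and fix $\psi$. Let $L$ be a finite connected simplicial complex and $c$ a map from its vertices to $X^*$. Choose a nonstandard $\Sigma$ that contains every standard compact set. Require also that it contain the sequences of moves given by Proposition \ref{prop:model} between the images of adjacent vertices. Let $\Lambda$ be the tether complex of the galaxy of these images.

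\begin{Prop}\label{prop:fill}
For $1\leq j\leq n-1$ there are homomorphisms $\lambda$, from the $j$-cycles of $L$ to $H_j(\Lambda)$, and $P\colon H_j(\Lambda)\to H_j(\safe(A))$ with the following properties. The function $D$ depends only on $n$ and $\psi$.
\begin{enumerate}
\item If the simplices of a cycle $\zeta$ have images of diameter at most $m$ and at distance at least $D(m)$ from $A$, then $P\lambda(\zeta)=c(\zeta)$.
\item If $s$ is an $n$-simplex and $\diam c(s)\leq m$, then $\lambda(\partial s)$ lies in a finite sum of groups of $D(m)$-corners that are within $D(m)$ of $c(s)$.
\item $P$ vanishes on the group of any $m$-corner at distance at least $D(m)$ from $A$.
\end{enumerate}
\end{Prop}
\begin{proof}
Preorder the graphs in the simplices of $\Lambda$ by setting $\Theta\leq\Theta'$ when the galaxy of $\Theta$ is a face of that of $\Theta'$. The nerve $\cl$ of this preorder is homotopy equivalent to $\Lambda$. A simplex $\Theta_0\leq\dots\leq\Theta_k$ has \emph{width} at most $m$ if its graphs have size at most $m$ and, for $a<b$, the graph $\Theta_b$ is $m$-close to $\Theta_a$ after forgetting.

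We first define $P$. Take a point of this simplex with positive barycentric coordinates $s_a$, and let $I_a$ be the type of $\Theta_a$. For real $R\geq0$, let $P_R$ send the point to $[\Theta_k(\bR)]$, where
\[
R_i=\Big\lfloor R\sum_{a\,:\,i\in I_a}s_a\Big\rfloor.
\]
Near a point of a face, the indices absent from that face have $R_i=0$. So by (P1), the local oscillation of $P_R$, jointly in the point and in $R$, is bounded in terms of the width. We have $|\bR|=\lfloor R\rfloor$, and $A$ consists of spines in $\Sigma$. Thus (P1) and (P2) give
\begin{equation}\label{eq:far}
d(\Theta_k(\bR),A)\geq\max\{R,\,d(\Theta_k,A)\}/D-D,
\end{equation}
with $D$ bounded in terms of the width. On any finite subcomplex, the maps $P_R$ for large standard $R$ are therefore safe and safely homotopic. They define $P$. By \eqref{eq:far}, on a cycle of bounded width that is far enough from $A$, we can compute $P$ using $P_0$.

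An octahedron of an $m$-corner $\Theta$ is represented in $\cl$ by the sphere with vertices $(\prod_{i\in J}g_i)\Theta_I$, for $J\subset I\neq\emptyset$. Here $\Theta_I$ is obtained by forgetting the indices outside $I$. By Lemma \ref{lem:retreat}, this sphere has bounded width and lies boundedly near $\Theta$. If $\Theta$ is far from $A$, its image under $P_0$ lies in one simplex of $\safe(A)$. This proves (3).

Say that a chain in $\cl$ has \emph{complexity} at most $m$ at a spine $x$ if its $\ell^1$-norm and its widths are at most $m$, and its vertices are $m$-close to $x$ in type $\emptyset$. Apply (U) to Propositions \ref{prop:homology} and \ref{prop:helly}, counting the sequences of moves involved as part of a solution. A reduced cycle of bounded complexity at $x$ and degree less than $n-1$ then bounds a chain of bounded complexity at $x$. In degree $n-1$, its class lies in a finite sum of groups of bounded corners boundedly near $x$.

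Send each vertex of $L$ to its image joined to $\delta_1$ by an arc. Extend this inductively to a chain map into $\cl$ in degrees up to $n-1$, so that the image of each simplex $s$ has complexity bounded in terms of $\diam c(s)$, at a point of $c(s)$. This defines $\lambda$, and (2) holds. For (1), both $c$ and the composite of this chain map with $P_0$ are carried by the full simplices on bounded neighborhoods of the sets $c(s)$. Far from $A$ these lie in $\safe(A)$, so the acyclic carrier theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
By (P2), $\mcg(S_n)$ is unbounded for $n\geq2$. So suppose that $2\leq n<n'$ and that $q\colon X\to X'$ is a quasi-isometry. Apply Proposition \ref{prop:fill} in $X'$ to a large sphere from Proposition \ref{prop:link}. Since $H_{n-1}(\Lambda)=0$ by Proposition \ref{prop:homology}, that sphere is null-homologous in $\safe(A)$. But $u$ takes the value $1$ on it.
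\end{proof}

\section{Quasi-isometries permute the cores}\label{sec:cores}

\begin{Prop}\label{prop:cores}
Let $n\geq4$ and let $q$ be a quasi-isometry of $X$. For each core $K_0$ there is a unique core $K$ such that $q(M(K_0))$ and $M(K)$ are at bounded Hausdorff distance.
\end{Prop}
\begin{proof}
The set $A=q(M(K_0))$ is locally finite and unbounded. Choose $x_0,x_1\in M(K_0)$ far apart; Step 3 determines how far.

\emph{Step 1: an octahedron that occurs near both $q(x_0)$ and $q(x_1)$.}
Let $L$ be the boundary of $[-R,R]^n\times[0,1]$, with its two levels mapped by $c_{x_0}$ and $c_{x_1}$. Apply Proposition \ref{prop:fill}, and let $\zeta_0,\zeta_1$ be the images under $\lambda$ of the boundaries of the two horizontal cubes. For large $R$ we have $uP(\zeta_0)=1$.

Call a corner \emph{null} if $P$ vanishes on its group. The simplices of the side annulus have diameters bounded independently of $R$, while their distance from $A$ grows with $R$. So for large $R$, the class $\zeta_0-\zeta_1$ lies in a sum of groups of null corners. Similarly, by Proposition \ref{prop:link}(1), $\zeta_\epsilon$ lies in a sum of groups of corners, each of which is either null or a bounded corner boundedly near $q(x_\epsilon)$. These last bounds do not depend on $x_0,x_1$ or $R$.

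For each $i$, apply Lemma \ref{lem:tree} to a connected family containing the families $\by_i$ of all these corners. Tensor products of edges of the resulting trees are linearly independent. Each group \eqref{eq:corner} in question is spanned by the products it contains, because $\ca_i(\by_i)$ is a subtree. Expand $\zeta_0$ in this basis. Some basis element $b$ with nonzero coefficient has $P(b)\neq0$. It belongs to the group of no null corner, so it has the same coefficient in $\zeta_1$. Hence, for $\epsilon=0,1$, it belongs to the group of a bounded corner boundedly near $q(x_\epsilon)$. Call the families of this corner $\by_i^\epsilon$.

The walls $Z_i=Z_i(\by_i^0\cup\by_i^1)$ are disjoint. By Lemma \ref{lem:wall}, $b=\prod(1-g_i)\tau$ for a top simplex $\tau$ and some $g_i\in\mcg(Z_i)$. Translate each of the two corners into $\tau$ by mapping classes of its own walls, and apply Lemma \ref{lem:shrink}. We obtain graphs $\Theta_0,\Theta_1\in\tau$ that are boundedly clean for $Z_1,\dots,Z_n$ and boundedly near $q(x_0),q(x_1)$. Since $P(b)\neq0$, Proposition \ref{prop:fill}(3) also gives:
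\begin{itemize}
\item[$(*)$] every $\Theta\in\tau$ that is boundedly clean for $Z_1,\dots,Z_n$ is boundedly near $A$.
\end{itemize}
Let $K$ be the closure of $\Sigma\sm\bigcup Z_i$. Walls have connected complements, so each component of $K$ touches at least two walls and therefore meets $\Theta_0$. In particular $K$ has boundedly many components.

\emph{Step 2: using local finiteness.}
Let $\Theta$ be as in $(*)$. Let $Y\subset K$ be a connected essential subsurface of finite complexity whose boundary meets $\Theta$ finitely, and suppose $Y$ is not a pair of pants. Choose a twist or pseudo-Anosov map $\phi$ of $Y$ such that $\phi^l\Theta$ meets $\Theta$ finitely for every standard $l$. These graphs lie in $\tau$ and are as clean as $\Theta$. So they are within a bounded distance $D$ of $A$.

We claim that $d(\Theta,X_Y)$ is bounded in each of two cases:
\begin{enumerate}[(a)]
\item some spine at finite distance misses $Y$;
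\item $Y$ contains a curve that is nonperipheral in $Y$ and nonseparating in $S$.
\end{enumerate}
In case (a), $\phi$ fixes that spine, so the $\phi^l\Theta$ stay in a ball of finite radius. As $A$ is locally finite, infinitely many of them are within $2D$ of one another. Unless $[\Theta]\in X_Y$, their projections to $Y$ are unbounded, so a geodesic between two of them meets $X_Y$. Since $\phi$ preserves $X_Y$, the claim follows.

In case (b), choose the curve $\alpha$ to meet $\Theta$ finitely. A graph at finite distance misses $\alpha$: add two parallel copies of it, join them in its complement, and delete the edges between them after recoloring. By (a), every $\phi^l\Theta$ is boundedly near $X_\alpha$. If (a) failed for $Y$, the projection to $Y$ would be coarsely Lipschitz on all of $X^*$. It would then be bounded on this pseudo-Anosov orbit, which is impossible.

\emph{Step 3: $K$ is a core.}
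First, $K$ has bounded genus. Suppose that $K\sm\Theta_0$ contains a connected subsurface $Y$ of finite genus $2g>0$ with one boundary curve. Join to $\Theta_0$ a curve that cuts off genus $g$ from $Y$, and recolor its inside. The resulting graph is as in $(*)$, with bounds independent of $g$. By Step 2 it is boundedly near a spine that misses $Y$, so Lemma \ref{lem:h}(b) bounds $g$.

Suppose now that $K$ is not a core. We claim that each component $C$ of $K$ has an index $k$ such that
\begin{itemize}
\item[$(**)$] $C$ has boundedly many boundary curves not on $Z_k$, and the walls other than $Z_k$ lie in one component of $\Sigma\sm C$.
\end{itemize}
A separating boundary curve of $C$ is the whole frontier of a wall. If all of them separated, then $C=K$ would be a core. So if $C$ contains no nonperipheral curve that is nonseparating in $S$, it is an annulus or a pair of pants with at most one separating boundary curve, and $(**)$ holds.

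Otherwise fix a large standard $N$. Choose $Y\subset C$ as in (b), containing $\Theta_0\cap C$. For each wall, let $Y$ contain $N$ of the boundary curves of $C$ on that wall, or all of them if there are fewer. By Step 2, a spine $x$ at distance bounded independently of $N$ from $\Theta_0$ misses $Y$. Let $k$ be the color of $Y$ for $x$.

The frontier curves of a wall are linearly independent in $H_1(S)$. For $i\neq k$, those of $Z_i$ that lie in $Y$ and miss $\Theta_0$ belong to $L_i(\Theta_0)\cap L_k(x)$. This space has bounded dimension, by Lemma \ref{lem:h}(a) and because $L_i(x)\cap L_k(x)=0$. For large $N$ this gives the first half of $(**)$. The ends other than $e_k$ lie in the component of $S\sm Y$ that contains $x$. Each component of $C\sm Y$ has a single color for $\Theta_0$, so it touches at most one wall, and removing it does not separate those ends. This gives the second half.

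By $(**)$, each $\Theta_\epsilon$ is boundedly near a graph that misses $C$. To build it, keep the part of $\Theta_\epsilon$ in the specified component of $\Sigma\sm C$ and add the boundary curves of $C$ not on $Z_k$. Give $C$ the color $k$, and reconnect within that component. Lemma \ref{lem:h}(c) applies, because $C$ has bounded genus. Hence $\mcg(C)$ moves $\Theta_\epsilon$ boundedly, as does each $\mcg(Z_i)$.

Apply Lemma \ref{lem:coc} in every wall and every component of $K$. This moves $\Theta_1$ a bounded distance, to a graph that meets $\Theta_0$ boundedly and differs from it in color only inside $K$. So $d(q(x_0),q(x_1))$ is bounded. We choose $x_0,x_1$ to violate this bound. Then $K$ is a core.

\emph{Step 4: $K$ is standard.}
The graph $\Theta_0$ meets some spine $x$ of $K$ boundedly and is boundedly near it. By $(*)$, all images of $x$ under elements of finite word length in $\mcg(K)$ are boundedly near $A$. In particular this applies to the standard powers of the twist about any curve $\alpha\subset x$ in $\sep_2$. So two standard spines have arbitrarily large annular distance at $\alpha$. Two given curves have annular distance above a universal constant at only finitely many curves \cite[Lemma 5.3]{BBF}. Hence $\alpha$ is standard. These curves fill $K$, so $K$ is standard, and so is $x$ by local finiteness. Thus $M(K)$ lies boundedly near $A$.

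Apply the same result to $K$ and a quasi-inverse $\bar q$. It gives a core $K_1$ with $M(K_1)$ boundedly near $\bar q(M(K))$, and hence near $M(K_0)$. A curve of $\sep_2$ has unbounded annular projection on $M(K_0)$ exactly when it lies in $K_0$. Therefore $K_1=K_0$, which gives the reverse inclusion. The same observation gives uniqueness.
\end{proof}

\section{Proof of Theorem \ref{thm:rigid}}\label{sec:rigid}

Let $n\geq5$ and let $q$ be a quasi-isometry of $X$. By \cite[Theorem 1.1]{BKMM}, every quasi-isometry of the extended mapping class group of the $n$-punctured sphere is within bounded distance of a left multiplication, with a bound depending only on the constants. A coarse equivalence of a finitely generated group is a quasi-isometry. So Proposition \ref{prop:cores} gives, for each core $K$, a homeomorphism $f_K$ onto another core such that
\begin{equation}\label{eq:local}
d(q(x),f_K(x))\ \text{ is bounded for }x\in M(K).
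\end{equation}
It remains to assemble these maps. In this section isotopies need not fix boundaries pointwise.

If $\alpha\in\sep_2$ lies in $K$, then $q$ takes an orbit of the twist about $\alpha$ to within finite distance of an orbit of the twist about $f_K(\alpha)$. Annular projections show that $\varphi(\alpha)=f_K(\alpha)$ is independent of $K$. Comparing the directions of the orbits shows that whether $f_K$ preserves orientation also depends only on $\alpha$.

\begin{Lem}\label{lem:endcurves}
If $\delta$ is a boundary curve of a core $K$, then $\varphi(\delta)=f_K(\delta)$ is independent of $K$. Either all the $f_K$ preserve orientation or all reverse it.
\end{Lem}
\begin{proof}
Say that $\delta$ cuts off $e_1$. Call two cores with boundary curve $\delta$ \emph{related} if they differ only beyond a common curve $\beta$ that encloses two ends other than $e_1$. They then share a sphere with $n-1\geq4$ holes. Their maps agree on $\beta$ and on all essential curves of that sphere. So the maps are isotopic on that sphere, and they agree on $\delta$.

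Given two cores with boundary curve $\delta$, choose a compact $\Sigma$ containing both, with $\delta_1=\delta$. By changing pairs of pants that enclose $e_2$ and $e_j$, we connect each core through related ones to a core whose $j$th boundary curve is $\delta_j$ for every $j\neq2$. Such cores form one $\mcg(\Sigma)$-orbit. Fix one of them, $K$. For $j\geq3$, let $\Sigma_j\subset\Sigma$ be the side containing $\delta_2,\delta_j$ of a curve in $K$ that encloses $e_2,e_j$. Capping $\delta_n,\dots,\delta_3$ in turn, the Birman exact sequence shows that $\mcg(K)$ and the $\mcg(\Sigma_j)$ generate $\mcg(\Sigma)$. Elements of these subgroups take $K$ to related cores. This proves the first statement.

Any two cores can be given a common first boundary curve by changing one pair of pants in each. This change retains a curve of $\sep_2$, so the second statement follows.
\end{proof}

After composing $q$ with a reflection, we may assume that all the $f_K$ preserve orientation. Let $\Sigma$ be compact, with boundary curves $\delta_i$ cutting off the ends. Any $n-1$ of them bound a common core, so the curves $\varphi(\delta_i)$ bound a subsurface $\Sigma'$ of the same kind.

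By an \emph{arc} we now mean a simple arc between distinct boundary curves. An arc $a\subset\Sigma$ extends to a tree joining any prescribed $n-1$ boundary curves that include its endpoints. A neighborhood of this tree and those curves is a core $K$. Put $\varphi(a)=f_K(a)$. The arc is determined by its two boundary curves and the curve of $\sep_2$ that surrounds it, so $\varphi(a)$ does not depend on $K$. Varying $K$ shows that it lies in $\Sigma'$. A triangle of arcs on three distinct boundary curves also lies in a core, so $\varphi$ preserves such triangles and their orientations.

\begin{Lem}\label{lem:arcs}
Some homeomorphism $f_\Sigma\colon\Sigma\to\Sigma'$ induces $\varphi$ on arcs.
\end{Lem}
\begin{proof}
Regard boundary curves as punctures. Choose an ideal triangulation $T$ of $\Sigma$ in which each triangle has three distinct vertices. One is obtained from a cyclic cover of the sphere, fully branched over three points, by subdividing triangles. Send each triangle to its image under $\varphi$. Orientations are preserved, so this defines a finite covering $f_\Sigma\colon\Sigma\to\Sigma'$. A quasi-inverse of $q$ gives a covering in the other direction. Comparing Euler characteristics shows that the degree is one.

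We prove that $\varphi(a)=f_\Sigma(a)$ by induction on the intersection number of $a$ with $T$. If it is zero, then $a$ is an edge of $T$. Otherwise the first edge $e$ crossed by $a$ has an endpoint that is not an endpoint of $a$. Follow $e$ from that endpoint to its first crossing with $a$, and cut $a$ there. This gives two arcs, each with fewer crossings with $T$, that form a triangle with $a$. Two sides and the orientation of a triangle determine the third side, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Suppose $\Sigma\subset\Sigma_1$ differ in just one boundary curve. The arcs of $\Sigma$ between the other boundary curves fill $\Sigma$ away from a collar of that curve, and $f_\Sigma$ and $f_{\Sigma_1}$ agree on them. So $f_{\Sigma_1}$ restricts to $f_\Sigma$, up to isotopy. Enlarging one boundary curve at a time shows that all the $f_\Sigma$ are compatible.

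These maps define an automorphism of the curve graph of $S$, whose inverse comes from a quasi-inverse of $q$. Every automorphism of the curve graph of an infinite-type surface is induced by a unique extended mapping class \cite{HMV,BDR}. Call this class $f$. Taking $\Sigma=K$ shows that $f$ restricts to $f_K$ on each core. By \eqref{eq:local}, $d(q(x),f(x))$ is bounded on all of $X$.

For uniqueness, let $g\in G$ have finite maximal displacement on $X$. Then $g$ preserves orientation and fixes every curve of $\sep_2$, as one sees from twist orbits. So it preserves each core and is trivial on it. It therefore fixes the arcs of every $\Sigma$, and hence every curve. Thus $g=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
Let $q\colon H\to G$ be a quasi-isometry. Conjugating left multiplication by $a\in H$ through $q$ gives a quasi-isometry of $G$, with constants independent of $a$. It is boundedly near left multiplication by a unique $f_a\in G$. Uniqueness makes $a\mapsto f_a$ a homomorphism. The distance from $f_a\,q(1)$ to $q(a)$ is bounded, so this homomorphism is a quasi-isometry.
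\end{proof}

\section{Low-index cases}\label{sec:low}
Theorem \ref{thm:class} covers every $n$, but we have not determined the quasi-isometry group for $n=2,3,4$. For $n=2,3$ the sets $M(K)$ are finite, so locating their images gives no information. For $n=4$, Proposition \ref{prop:cores} shows that the cores are permuted, but the mapping class group of a four-punctured sphere is virtually free and is not itself rigid.

\begin{Question}
Does Theorem \ref{thm:rigid} hold for Jacob's ladder, the tripod and $S_4$?
\end{Question}

\end{document}
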